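\documentclass[a4paper,oneside,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{num}[equation]{}

\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\nCat}{n\mathrm{Cat}}
\newcommand{\wCat}{\mathrm{Cat}_{(\infty,n)}}
\newcommand{\bCat}{\mathbf{Cat}}
\newcommand{\bnCat}{n\mathbf{Cat}}
\newcommand{\bwCat}{\mathbf{Cat}_{(\infty,n)}}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\Idem}{\mathrm{Idem}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
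\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Strict $n$-categories as models of $(\infty,n)$-categories\\ via split arrows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a strict $n$-category $C$, $1\le n\le\omega$, let $LC$ be the $(\infty,n)$-category obtained by making all the sections and retractions of $C$ into equivalences. We show that $L$ exhibits $(\infty,n)$-categories as a localization of strict $n$-categories, taken with no marking or other additional structure, and that this localization comes from a left proper combinatorial model structure. In particular, the category of small categories carries a model structure for the theory of $\infty$-categories. The result extends to the higher cells: the $(\infty,2)$-category of $\infty$-categories is a localization of the usual 2-category of categories, and the homotopy 2-category of $\infty$-categories is the corresponding bicategorical localization.
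\end{abstract}

\section{Introduction}

This article is about the higher categories that can be obtained by inverting \emph{split} arrows, that is, sections and retractions. These are the mildest localizations, since the inverse of a split arrow is already present. Descotte, Dubuc and Szyld \cite{DDS} show that the bicategorical localization at a suitable class generated by split arrows has the same objects and arrows as the original bicategory, and that its new 2-cells are homotopies. Their motivation is the theory of model bicategories \cite{DDS2}, which they propose as a possible setting for $(\infty,2)$-category theory. It is then natural to ask how much of higher category theory is reached by such localizations. We show that all of it is, and that the class of arrows to be inverted does not even have to be chosen.

Let us recall what is known. Dwyer and Kan \cite{DK} associate an $\infty$-category to a category \emph{together with} a class of weak equivalences, and Barwick and Kan \cite{BK} prove that these pairs model all $\infty$-categories. They also model $(\infty,n)$-categories by categories with several distinguished subcategories \cite{BK2}. For categories without additional structure, the classical result is Thomason's theorem \cite{Th} that they model homotopy types. Strict $n$-categories also model homotopy types \cite{Ga}, and the model structure conjectured for them in \cite{AM} has recently been established \cite{OA}. In these last results every cell is inverted, so all the directed information is lost. If no cell is inverted, strict $n$-categories give only very special $(\infty,n)$-categories, see for example \cite{Si}. The construction we study lies between these two extremes.

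\smallskip
\noindent{\bf The functor $L:\nCat\to\wCat$.} Given a strict $n$-category $C$, we regard it as an $(\infty,n)$-category and we invert \emph{all} its split 1-cells. Since every $n$-functor preserves split arrows, this defines a functor $L$. It preserves finite products, and it does not change posets or groupoids. We let $\W$ be the class of $n$-functors that $L$ maps to equivalences.
\smallskip

We first prove that $\W$ is the class of weak equivalences of a left proper combinatorial model structure on $\nCat$ (Theorem \ref{th:model}). The main theorem of this article (Theorem \ref{th:main}) states that, for $1\le n\le\omega$, the functor $L$ induces an equivalence of $\infty$-categories
$$\nCat[\W^{-1}]\;\simeq\;\wCat,$$
and that the model structure is Quillen equivalent to that of Rezk's $\Theta_n$-spaces. As far as we know this is new already for $n=1$, where it says that plain categories model $\infty$-categories.

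We then take into account that strict $n$-categories form a strict $(n+1)$-category, and we show that its localization at $\W$ is the $(\infty,n+1)$-category of $(\infty,n)$-categories (Theorem \ref{th:higher}). For $n=1$ we obtain a statement about localization of bicategories in the sense of \cite{Pr}, \cite{DDS} (Corollary \ref{cor:bicat}): the homotopy 2-category of $\infty$-categories, in which \cite{RV} develops $\infty$-category theory, is the localization at $\W$ of the 2-category of small categories, functors and natural transformations. In the appendix we invert idempotents instead of split arrows, and we deduce that the 2-category of presheaf topoi also localizes to that of $\infty$-categories.

The proofs rest on one explicit construction. To a span of strict $n$-functors we associate its Grothendieck construction, and we freely adjoin a section to each of its structural arrows. Two facts have to be checked: adjoining these sections creates no higher homotopy (Lemma \ref{lem:sections}), and it creates no unwanted split arrows (Lemma \ref{lem:split}). The result is a mapping cylinder which plays for $L$ the role that Dwyer maps play in \cite{Th}, \cite{BK} and \cite{HORR}. We do not use the theorems of Thomason or of Barwick and Kan.

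We make no claim that the model structure is right proper or that it satisfies the two-dimensional axioms of \cite{DDS2}, and we have no simple description of its fibrant objects.

\section{Preliminaries on strict and weak $n$-categories}

We fix $1\le n\le\omega$, with the convention $\omega\pm1=\omega$. We use the language of $\infty$-categories of \cite{HTT}. We write $\Cat_\infty$ for the $\infty$-category of small $\infty$-categories, $\PP(A)$ for that of presheaves of spaces on $A$, and $\Map$ for mapping spaces. Large categories are treated as small ones in a larger universe. The word \emph{arrow} always means 1-cell.

\begin{num}\label{n:strict}
{\bf Strict $n$-categories.} The category $\nCat$ of small strict $n$-categories is the category of categories enriched in $(n-1)\Cat$, where $0\Cat$ is the category of sets. It is locally finitely presentable and cartesian closed.

Let $\Theta_n\subset\nCat$ be Joyal's category of pasting shapes, so that $\Theta_1=\Delta$ and $\Theta_0$ consists of the point. Its objects are finitely presentable, and their only split arrows are the identities. They are connected, that is, $\Hom(\theta,-)$ preserves coproducts. The nerve $NC=\Hom(-,C)$ is a fully faithful functor from $\nCat$ to presheaves of sets on $\Theta_n$ \cite{Be}.

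For an $n$-category $C$ and $\theta\in\Theta_{n-1}$, we let $C_\theta$ be the ordinary category with the same objects as $C$ and with
$$C_\theta(x,y)=\Hom(\theta,C(x,y)).$$
We call these categories the \emph{levels} of $C$. When $\theta$ is the point we obtain the underlying category $C_0$. As the point is terminal in $\Theta_{n-1}$, an arrow of $C$ gives an arrow in each level. The functor $C\mapsto C_\bullet$ from $\nCat$ to $\Fun(\Theta_{n-1}^{\op},\Cat)$ is fully faithful, because the nerve of $(n-1)$-categories is. In particular, a square in $\nCat$ which is a pushout in each level is a pushout.
\end{num}

\begin{num}\label{n:weak}
{\bf $(\infty,n)$-categories.} The $\infty$-category $\wCat$ is the full subcategory of $\PP(\Theta_n)$ given by the presheaves that satisfy the Segal and completeness conditions of \cite{Re} (see \cite{Lo} for $n=\omega$). We use the following standard facts.

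\smallskip
\noindent{\bf S1.} The subcategory $\wCat$ is closed under filtered colimits. Its inclusion has a left adjoint $\rho$ which preserves finite products, and $\wCat$ is cartesian closed. An arrow of the internal hom $\Fun(X,Y)$ is an equivalence if and only if its components are (\cite{Re}, \cite{Lo}).

\smallskip
\noindent{\bf S2.} Restriction along the functor $\Delta\times\Theta_{n-1}\to\Theta_n$, $([p],\theta)\mapsto[p](\theta,\dots,\theta)$, is fully faithful on the presheaves that satisfy the Segal conditions. If $Y$ is also complete, then for each $\theta$ the resulting simplicial space $Y_\theta$ is a complete Segal space, that is, an $\infty$-category (\cite{BR}, \cite{Ha}; the case $n=\omega$ follows from the finite ones, since $\Theta_\omega$ is the union of the $\Theta_n$).

\smallskip
A strict $n$-category $C$ determines the $(\infty,n)$-category $\widehat C=\rho NC$. By {\bf S1}, the functor $C\mapsto\widehat C$ preserves finite products. It preserves coproducts and filtered colimits because $N$ does. By {\bf S2}, for $X,Y\in\wCat$ we have natural equivalences
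\begin{equation}\label{eq:levels}
\Map(X,Y)\simeq\Map(X_\bullet,Y_\bullet),\qquad \Map(\widehat C,Y)\simeq\Map(C_\bullet,Y_\bullet),
\end{equation}
where the right hand sides are mapping spaces of $\Fun(\Theta_{n-1}^{\op},\Cat_\infty)$.
\end{num}

\begin{num}\label{n:loc}
{\bf Localizations.} Given a set $S$ of arrows of $X\in\wCat$, the localization $X\to X[S^{-1}]$ is obtained by pushing out along $[1]\to[0]$ at each arrow of $S$. It identifies $\Map(X[S^{-1}],Y)$ with the union of those components of $\Map(X,Y)$ whose functors \emph{invert} $S$, that is, map its arrows to equivalences.

Recall that the colimit of a diagram in $\Cat_\infty$ is, naturally in the diagram, the localization of its Grothendieck construction at the cocartesian arrows \cite[3.3.4.3]{HTT}.
\end{num}

\begin{num}\label{n:ret}
{\bf Split arrows.} If $t:a\to e$ and $s:e\to a$ are arrows of a strict $n$-category with $ts=\id_e$, we say that $s$ is a \emph{section}, that $t$ is a \emph{retraction}, and that both are \emph{split}. We denote by $\Ret$ the category generated by such a pair. The object $e$ is terminal in $\Ret$, so the localization of $\Ret$ at $s$ and $t$ is the point.

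The category $\Ret$ has the same presentation as an $\infty$-category \cite[\S4.4.5]{HTT}. That is, to extend an arrow $t$ of an $\infty$-category to a functor defined on $\Ret$ is to give an arrow $s$ and a homotopy $ts\simeq\id$. When $t$ is an equivalence, the space of such extensions is contractible.
\end{num}

\begin{num}\label{n:smith}
{\bf Model structures.} We will use the following form of Smith's theorem \cite[\S A.2.6]{HTT}. Let $\W$ be a class and $I$ a set of morphisms of a locally presentable category, and assume that:

\smallskip
\noindent{\bf M1.} $\W$ contains the isomorphisms, satisfies the 2 out of 3 property, is closed under filtered colimits, and each of its members is a filtered colimit of members of a fixed subset of $\W$.

\noindent{\bf M2.} $\W$ is stable under cobase change along pushouts of members of $I$.

\noindent{\bf M3.} Every morphism with the right lifting property with respect to $I$ is in $\W$.

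\smallskip
\noindent Then there is a left proper combinatorial model structure with weak equivalences $\W$ and generating cofibrations $I$.

The $\infty$-categorical localization of a combinatorial model category is presentable, its colimits are computed by homotopy colimits, and each diagram in it indexed by a small ordinary category comes from a strict diagram \cite[1.3.4.22--25]{HA}.
\end{num}

\section{The localization at the split arrows}

\begin{definition}\label{def:L}
For a strict $n$-category $C$, we let $LC$ be the localization of $\widehat C$ at the set of all the split arrows of $C$. This defines a functor $L:\nCat\to\wCat$ and a natural map $\widehat C\to LC$. We denote by $\W$ the class of $n$-functors $f$ such that $Lf$ is an equivalence.
\end{definition}

Thus $LC=\widehat C$ when all the split arrows of $C$ are invertible, in particular for $C\in\Theta_n$. On the other hand, $L\Ret$ is the point.

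\begin{example}
Let $C$ be the ordinary category generated by $d_0,d_1:X\to W$, $s:W\to X$ and $h:W\to Y$, with the relations $sd_0=sd_1=\id_X$ and $hd_0=hd_1$. In the terminology of \cite{DDS}, this is a homotopy from the arrow $hd_0$ to itself. The full subcategory on $X$ and $W$ is $\Delta_{\le1}$, and $L$ inverts all its arrows. Therefore $\Map_{LC}(X,Y)$ is the homotopy colimit of the presheaf $C(-,Y)$ on $\Delta_{\le1}$. This presheaf is the reflexive graph with one vertex and one nondegenerate edge, so $\Map_{LC}(X,Y)$ is a circle.
\end{example}

\begin{proposition}\label{prop:basic}
The functor $L$ preserves coproducts, filtered colimits and finite products.
\end{proposition}

\begin{proof}
The functor $C\mapsto\widehat C$ preserves all three. A split arrow of a coproduct comes from a split arrow of one summand. Since $\Ret$ is finitely presentable, a split arrow of a filtered colimit comes from a split arrow of some stage. This gives the first two statements.

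By {\bf S1}, $LC\times LD$ is the localization of $\widehat C\times\widehat D$ at the arrows $(u,\id)$ and $(\id,v)$, with $u$ and $v$ split. These arrows are split in $C\times D$. Conversely, the components of a split arrow $(u,v)$ are split, and $(u,v)=(u,\id)(\id,v)$. Finally, $L$ clearly preserves the point.
\end{proof}

\medskip
\noindent{\bf Adjoining sections.} Let $G$ be an ordinary small category, and let $T$ be a set of epimorphisms $t:a_t\to e_t$ of $G$. We denote by $G\langle T\rangle$ the category obtained by freely adjoining, for each $t\in T$, an arrow $s_t$ with $ts_t=\id$. It is defined by the pushout in $\Cat$
\begin{equation}\label{eq:sections}
\vcenter{\xymatrix{\coprod_T[1]\ar[r]\ar[d]&G\ar[d]\\ \coprod_T\Ret\ar[r]&G\langle T\rangle.}}
\end{equation}
A \emph{reduced word} of length $k\ge0$ is a composable sequence
\begin{equation}\label{eq:word}
g_k\,s_{t_k}\,g_{k-1}\,\cdots\,g_1\,s_{t_1}\,g_0
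\end{equation}
in which the $g_j$ are arrows of $G$ and, for $j\ge1$, the arrow $g_j$ is not of the form $mt_j$ with $m$ in $G$. There is no condition on $g_0$.

\begin{lemma}\label{lem:sections}
Each arrow of $G\langle T\rangle$ is the composite of a unique reduced word, and the square \eqref{eq:sections} is a pushout in $\Cat_\infty$.
\end{lemma}

\begin{proof}
Let $P$ be the pushout in $\Cat_\infty$. The left vertical functor in \eqref{eq:sections} is bijective on objects, so $G\to P$ is essentially surjective and the homotopy category of $P$ is equivalent to $G\langle T\rangle$. It thus suffices to show that $\Map_P(x,y)$ is the discrete set $X(x)$ of reduced words from $x$ to $y$. We fix $y$, and we identify the presheaf that it represents.

By \ref{n:ret}, a presheaf of spaces on $P$ is a presheaf $Z$ on $G$ together with maps $\sigma_t:Z(a_t)\to Z(e_t)$ and homotopies $\sigma_t\,t^*\simeq\id$. We give $X$ such a structure. Call \emph{stem} the result of deleting the letter $g_0$ from a reduced word with target $y$. Write $e(w)$ for the source of a stem $w$, the source of the empty stem being $y$. Then
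$$X=\coprod_w G(-,e(w))$$
is a presheaf on $G$. Since $t$ is an epimorphism, $t^*:X(e_t)\to X(a_t)$ is injective. The complement $X'_t$ of its image consists of the words $wg$ such that $g$ does not factor through $t$. The assignment $wg\mapsto wgs_t$ is a bijection from $\coprod_tX'_t$ to the set of nonempty stems. We define $\sigma_t$ as the inverse of $t^*$ on the image of $t^*$, and by $\sigma_t(wg)=wgs_t\,\id$ on $X'_t$.

Now let $Z$ be any presheaf on $P$. A map $X\to Z$ is a map $\varphi$ of presheaves on $G$ together with, for each $t$, a homotopy $\varphi\sigma_t\simeq\sigma_t\varphi$ of maps $X(a_t)\to Z(e_t)$ under $X(e_t)$. As $X(a_t)=X(e_t)\amalg X'_t$, this amounts to a homotopy between the restrictions to $X'_t$. Hence $\Map(X,Z)$ is the space of families of points $z_w\in Z(e(w))$, one for each stem, together with a path
$$z_{wgs_t}\simeq\sigma_t(g^*z_w)$$
for each nonempty stem $wgs_t$.

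This space is the limit over $k$ of the spaces of such data indexed by the stems of length at most $k$. The fibres of each map in this tower are products of spaces of paths with one fixed end, so they are contractible. It follows that evaluation at $\id_y\in X(y)$ is an equivalence $\Map(X,Z)\to Z(y)$. By the Yoneda lemma $X\simeq\Map_P(-,y)$. Each word is obtained from $\id_y$ by acting with its letters, so it corresponds to its composite.
\end{proof}

\medskip
\noindent{\bf The double mapping cylinder.} Consider a span of strict $n$-functors
$$E_0\xleftarrow{\;f_0\;}A\xrightarrow{\;f_1\;}E_1.$$

\begin{num}\label{n:cyl}
Let $G$ be its Grothendieck construction. This is the $n$-category whose objects are those of the three \emph{parts} $A$, $E_0$, $E_1$, which contains each part as a full subcategory, and which has
$$G(a,y)=E_i(f_ia,y)\qquad\text{for } a\in A,\ y\in E_i.$$
All the other homs between different parts are empty. Let $t_{i,a}:a\to f_ia$ be the arrow given by the identity of $f_ia$. We say that $E_i$ is the \emph{side} of $t_{i,a}$, and we let $T$ be the set of all these arrows.

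Precomposition with $t_{i,a}$ is a map $G(f_ia,y)\to G(a,y)$. It is an isomorphism if $y\in E_i$, and its domain is empty otherwise. So in each level $G_\theta$ the arrows of $T$ are epimorphisms, and a word \eqref{eq:word} is reduced if and only if
\begin{equation}\label{eq:reduced}
\text{for each } j\ge1,\text{ the target of } g_j \text{ is not in the side of } t_j.
\end{equation}
This condition involves only objects. Define $(n-1)$-categories
$$K(x,y)=G(x,y)\ \amalg\coprod_{k\ge1,\ t_1,\dots,t_k}G(a_{t_k},y)\times G(a_{t_{k-1}},e_{t_k})\times\dots\times G(x,e_{t_1}),$$
where the coproduct runs over the sequences whose sides alternate and such that $y$ is not in the side of $t_k$. Since $\theta$ is connected, Lemma \ref{lem:sections} gives $\Hom(\theta,K(x,y))=G_\theta\langle T\rangle(x,y)$, naturally in $\theta$. As the nerve of $(n-1)$-categories is fully faithful, the $K(x,y)$ are the homs of a strict $n$-category
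$$K=K(f_0,f_1),\qquad\text{with levels}\quad K_\theta=G_\theta\langle T\rangle.$$
It is functorial in the span, and it comes with natural $n$-functors $E_i\to K$. Note that the sections are not required to be natural in $a$.
\end{num}

The functor $L$ inverts the arrows of $T$, because they are now split. The next lemma shows that it inverts nothing more than it should.

\begin{lemma}\label{lem:split}
Let $F$ be a functor from $K_0$ to an ordinary category. If $F$ inverts $T$ and the split arrows of $E_0$ and $E_1$, then $F$ inverts all the split arrows of $K$.
\end{lemma}

\begin{proof}
We first compute the composite of two reduced words,
$$u=g_k\,s_{t_k}\cdots s_{t_1}\,g_0\qquad\text{and}\qquad v=h_l\,s_{t'_l}\cdots s_{t'_1}\,h_0.$$
If $k=0$, or if the target of $h_0$ is not in the side of $t_k$, we obtain a reduced word of length $k+l$ by composing $h_0$ with $g_k$. Otherwise $h_0g_k=mt_k$, where $m$ is an arrow of the side of $t_k$, and
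$$vu=h_l\,s_{t'_l}\cdots s_{t'_1}\,(mg_{k-1})\,s_{t_{k-1}}\cdots g_0.$$
The targets of $mg_{k-1}$ and of $g_{k-1}$ are in the same part, so by \eqref{eq:reduced} this word is reduced. Its length is $k+l-1$, and in this case $k\ge1$.

Assume now that $u:x\to y$ and $vu=\id_x$. It suffices to show that $Fv$ is invertible. By the computation above, $l=0$ and $k\le1$. In particular $v$ is an arrow of $G$.

If $k=0$, there are arrows of $G$ in both directions between $x$ and $y$, so $u$ and $v$ lie in a single part. If this part is $E_0$ or $E_1$ we are done. If it is $A$, then $t_{0,x}\,v=f_0(v)\,t_{0,y}$ and $f_0(v)$ is split in $E_0$, so $Fv$ is invertible.

If $k=1$, write $u=g_1s_tg_0$ with $t=t_{i,a}$. Then $x\in E_i$, $vg_1=mt$ and $mg_0=\id_x$. By \eqref{eq:reduced} the object $y$ is not in $E_i$. Since $v:y\to x$ is an arrow of $G$, we must have $y\in A$. Thus $g_1$ is an arrow of $A$, $v=v'\,t_{i,y}$ for an arrow $v'$ of $E_i$, and $m=v'f_i(g_1)$. The equation $v'f_i(g_1)g_0=\id_x$ shows that $v'$ is split in $E_i$. Hence $Fv'$ is invertible, and so is $Fv$.
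\end{proof}

\begin{proposition}\label{prop:pushout}
There is an equivalence $LK(f_0,f_1)\simeq LE_0\amalg_{LA}LE_1$, natural in the span and compatible with the maps from $LE_0$ and $LE_1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sections} and the last sentence of \ref{n:ret}, the functor $G_\theta[T^{-1}]\to K_\theta[T^{-1}]$ is an equivalence of $\infty$-categories. The category $G_\theta$ is the Grothendieck construction of the span of levels, and its cocartesian arrows are composites of arrows of $T$ and isomorphisms. So by \ref{n:loc},
$$K_\theta[T^{-1}]\simeq(E_0)_\theta\amalg_{A_\theta}(E_1)_\theta\quad\text{in }\Cat_\infty,$$
naturally in $\theta$ and in the span.

Let $Y\in\wCat$. A map $K_\bullet\to Y_\bullet$ which inverts $T$ in $K_0$ inverts $T$ in every level. Using \eqref{eq:levels}, the space of functors $\widehat K\to Y$ that invert $T$ is therefore
$$\Map(\widehat{E_0},Y)\times_{\Map(\widehat A,Y)}\Map(\widehat{E_1},Y).$$
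Apply Lemma \ref{lem:split} to the induced functor from $K_0$ to the homotopy category of $Y_0$. It shows that $\Map(LK,Y)$ is the subspace in which both coordinates invert the split arrows. Since $\Map(LA,Y)$ is a union of components of $\Map(\widehat A,Y)$, this subspace is $\Map(LE_0,Y)\times_{\Map(LA,Y)}\Map(LE_1,Y)$.
\end{proof}

\medskip
\noindent{\bf The model structure.}

\begin{definition}
An $n$-functor $j:A\to B$ is \emph{flat} if, for every $g:A\to C$, the functor $L$ maps the pushout square of $j$ and $g$ to a pushout square of $\wCat$.
\end{definition}

Flat $n$-functors are closed under pushouts, composition and retracts. By Proposition \ref{prop:basic} they are also closed under transfinite composition.

For $f:A\to B$ we put $M(f)=K(\id_A,f)$, and we let $j_f:A\to M(f)$ be the inclusion of the part $E_0=A$. There is an $n$-functor $p_f:M(f)\to B$ which is $f$ on both copies of $A$, is the identity on $B$, and maps the arrows of $T$ and their sections to identities.

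\begin{proposition}\label{prop:factor}
We have $f=p_f\,j_f$, where $j_f$ is flat and $p_f\in\W$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:pushout}, $LM(f)\simeq LA\amalg_{LA}LB$. So the inclusion $B\to M(f)$ is in $\W$, and hence so is its retraction $p_f$.

Let $g:A\to C$. We claim that the square
$$\xymatrix{A\ar[r]^-{j_f}\ar[d]_g&K(\id_A,f)\ar[d]\\ C\ar[r]&K(g,f)}$$
is a pushout in $\nCat$. By \ref{n:strict} it suffices to check this in each level. A functor $K(f_0,f_1)_\theta\to D$ consists of functors $u:A_\theta\to D$ and $u_i:(E_i)_\theta\to D$, natural transformations $u\Rightarrow u_if_i$, and a section for each of their components. The remaining data depend on $u_0$ only through $u_0f_0$, which proves the claim.

By the naturality in Proposition \ref{prop:pushout}, the image of this square under $L$ is
$$\xymatrix{LA\ar[r]\ar[d]&LA\amalg_{LA}LB\ar[d]\\ LC\ar[r]&LC\amalg_{LA}LB,}$$
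which is a pushout.
\end{proof}

\begin{theorem}\label{th:model}
There is a left proper combinatorial model structure on $\nCat$ whose class of weak equivalences is $\W$. Its cofibrations are generated by the $n$-functors $j_f$, where $f$ runs over the $n$-functors between finitely presentable $n$-categories. Every cofibration is flat.
\end{theorem}

\begin{proof}
Let $I$ be a set of representatives of these $j_f$. We check the conditions in \ref{n:smith}.

{\bf M1.} The class $\W$ contains the isomorphisms and satisfies 2 out of 3. It is closed under filtered colimits by Proposition \ref{prop:basic}. It is the inverse image of the equivalences under an accessible functor, so it is an accessible and accessibly embedded subcategory of the arrow category of $\nCat$ \cite[5.4.6.6]{HTT}. This gives the required subset.

{\bf M2.} A pushout of a member of $I$ is flat by Proposition \ref{prop:factor}, and equivalences of $\wCat$ are stable under cobase change.

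{\bf M3.} Let $f:C\to D$ have the right lifting property with respect to $I$. Write $f$ as a filtered colimit of $n$-functors $f_\alpha:C_\alpha\to D_\alpha$ between finitely presentable $n$-categories. The square
$$\xymatrix{C_\alpha\ar[rr]\ar[d]_{j_{f_\alpha}}&&C\ar[d]^f\\ M(f_\alpha)\ar[r]_-{p_{f_\alpha}}\ar@{-->}[urr]&D_\alpha\ar[r]&D}$$
has a diagonal. So the morphism $f_\alpha\to f$ of the arrow category factors through $p_{f_\alpha}\in\W$.

Now apply $L$ and evaluate at an object of $\Theta_n$. By Proposition \ref{prop:basic} and {\bf S1}, we obtain a map of spaces $\phi$ which is a filtered colimit of maps $\phi_\alpha$, and each $\phi_\alpha\to\phi$ factors through an equivalence. A homotopy commutative square from $S^{k-1}\to*$ to $\phi$, with $k\ge0$, factors through some $\phi_\alpha$. It then factors through an equivalence, and so it has a diagonal. Thus $\phi$ is an equivalence, and $f\in\W$.

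The last statement follows from the closure properties of flat $n$-functors.
\end{proof}

\medskip
\noindent{\bf The universal property of $L$.} Let $\gamma:\nCat\to\M=\nCat[\W^{-1}]$ be the $\infty$-categorical localization, and let $\overline L:\M\to\wCat$ be the functor with $\overline L\gamma\simeq L$.

\begin{lemma}\label{lem:cons}
The functor $\overline L$ is conservative and preserves small colimits.
\end{lemma}

\begin{proof}
Up to equivalence, every morphism of $\M$ is of the form $\gamma f$. So $\overline L$ is conservative by the definition of $\W$. Coproducts in $\M$ are computed by coproducts of cofibrant objects, and $L$ preserves these by Proposition \ref{prop:basic}. Pushouts in $\M$ are computed by pushouts of cofibrations between cofibrant objects, and $L$ preserves these because cofibrations are flat. Coproducts and pushouts generate all small colimits.
\end{proof}

We can now prove the main result of this article.

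\begin{theorem}\label{th:main}
For $1\le n\le\omega$, the functor $L$ induces an equivalence of $\infty$-categories $\nCat[\W^{-1}]\simeq\wCat$. Moreover, there is a left Quillen equivalence from the projective model structure for complete Segal $\Theta_n$-spaces to the model structure of Theorem \ref{th:model}.
\end{theorem}

\begin{proof}
Let $H:\PP(\Theta_n)\to\M$ be the colimit preserving extension of the restriction of $\gamma$ to $\Theta_n$. The functors $\overline LH$ and $\rho$ preserve colimits, and they agree on $\Theta_n$ since $L\theta=\widehat\theta$. Hence $\overline LH\simeq\rho$. As $\overline L$ is conservative, $H$ inverts all the morphisms that $\rho$ inverts. So $H\simeq\overline H\rho$ for a functor $\overline H:\wCat\to\M$, and $\overline L\,\overline H\simeq\id$.

To show that $\overline H\,\overline L\simeq\id$, it suffices to construct a natural equivalence $\overline HL\simeq\gamma$. There is a natural map
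$$\varepsilon_C:\ H(NC)=\colim_{\theta\to C}\gamma\theta\longrightarrow\gamma C.$$
Since $\widehat C=\colim_{\theta\to C}\widehat\theta$, the image of $\varepsilon_C$ under $\overline L$ is the localization $\widehat C\to LC$. This is not an equivalence in general, and we correct it as follows.

Let $R(C)$ be the set of $n$-functors $\Ret\to C$, regarded as a discrete $n$-category. Evaluation and projection give a span, natural in $C$,
\begin{equation}\label{eq:span}
C\longleftarrow\Ret\times R(C)\longrightarrow R(C).
\end{equation}
Let $\ell(C)$ be the pushout in $\PP(\Theta_n)$ of its nerve. By \ref{n:ret}, the map $\widehat C\to\rho\,\ell(C)$ is the localization at the split arrows, so $\rho\,\ell\simeq L$.

The right leg of \eqref{eq:span} is in $\W$. Therefore the pushout in $\M$ of the image of \eqref{eq:span} under $\gamma$ is $\gamma C$. Applying $\varepsilon$ to the span and taking pushouts, we obtain a natural map
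$$\alpha_C:H\ell(C)\longrightarrow\gamma C$$
which extends $\varepsilon_C$. Its image under $\overline L$ is a map $\rho\,\ell(C)\to LC$ under $\widehat C$, between two localizations of $\widehat C$ at the same arrows. So $\overline L\alpha_C$ is an equivalence, and by Lemma \ref{lem:cons} so is $\alpha_C$. We conclude that
$$\overline HL\simeq\overline H\rho\,\ell\simeq H\ell\simeq\gamma.$$

For the second statement we use \cite{Du}. Up to a natural weak equivalence, the inclusion $\Theta_n\to\nCat$ extends to a left Quillen functor on the projective model category of simplicial presheaves on $\Theta_n$. Its derived functor is $H$. Since $H$ inverts what $\rho$ inverts, the functor remains left Quillen for the Bousfield localization whose local objects are the complete Segal $\Theta_n$-spaces. There its derived functor is the equivalence $\overline H$.
\end{proof}

\begin{corollary}\label{cor:rect}
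Every $(\infty,n)$-category is equivalent to $LC$ for some strict $n$-category $C$. More generally, every homotopy coherent diagram of $(\infty,n)$-categories, indexed by a small ordinary category, is equivalent to the image under $L$ of a strictly commutative diagram of strict $n$-functors.
\end{corollary}

\begin{proof}
This follows from Theorems \ref{th:model} and \ref{th:main} and the last paragraph of \ref{n:smith}.
\end{proof}

\begin{remark}
Since the model structure is left proper and combinatorial, each accessible localization of $\wCat$ is presented by a left Bousfield localization of $\nCat$. This applies to $(\infty,k)$-categories for every $k<n$. For $k=0$, the homotopy type assigned to $C$ is the homotopy colimit of $NC$, which is that of the Street nerve \cite{AM2}. We thus recover the theorem of \cite{Ga} that strict $n$-categories model homotopy types, although not the particular model structure of \cite{AM}, \cite{OA}.
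\end{remark}

\begin{remark}
Let $\mathcal V$ be a full reflective subcategory of $(n-1)\Cat$ which contains $\Theta_{n-1}$ and is closed under coproducts and filtered colimits. The homs of $K(f_0,f_1)$ are coproducts of finite products of homs of $A$, $E_0$ and $E_1$, so the construction in \ref{n:cyl} preserves $\mathcal V$-categories. Theorems \ref{th:model} and \ref{th:main} then hold for $\mathcal V$-categories, with the same proofs. For example, categories enriched in posets model $(\infty,2)$-categories.
\end{remark}

\medskip
\noindent{\bf The higher cells.} Let $\bnCat$ be the strict $(n+1)$-category of strict $n$-categories, and let $\bwCat$ be the $(\infty,n+1)$-category of $(\infty,n)$-categories. Both are given by the cartesian closed structures. Their levels are indexed by $\theta\in\Theta_n$, and an arrow $C\to D$ in the level $\theta$ is a functor $C\times\theta\to D$. More precisely, $(\bnCat)_\theta$ is the full subcategory of $\nCat_{/\theta}$ on the projections $C\times\theta\to\theta$, and $(\bwCat)_\theta$ is the full subcategory of $(\wCat)_{/\widehat\theta}$ on the projections $X\times\widehat\theta\to\widehat\theta$. Both are functorial in $\theta$ by pullback.

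The functor $L$ preserves finite products and $L\theta=\widehat\theta$. So it induces functors $\mathbf L_\theta$ between the levels, naturally in $\theta$. By \eqref{eq:levels} these define a functor of $(\infty,n+1)$-categories $\mathbf L:\bnCat\to\bwCat$, where we omit the hat on the source.

\begin{theorem}\label{th:higher}
The functor $\mathbf L$ is the localization of $\bnCat$ at $\W$. That is, for every $(\infty,n+1)$-category $Y$, precomposition with $\mathbf L$ is an equivalence from $\Fun(\bwCat,Y)$ to the full subcategory of $\Fun(\bnCat,Y)$ on the functors that invert $\W$.
\end{theorem}

\begin{proof}
Fix $\theta\in\Theta_n$. The functor $i:\nCat=(\bnCat)_0\to(\bnCat)_\theta$ is the identity on objects. It has a left adjoint $u$, with $uC=C\times\theta$, and the counit is the projection. Put $\W_\theta=i(\W)$. By Proposition \ref{prop:basic} we have $u(\W_\theta)\subset\W$, so the adjunction descends to the $\infty$-categorical localizations. Together with Theorem \ref{th:main}, this gives
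$$\Map_{(\bnCat)_\theta[\W_\theta^{-1}]}(C,D)\;\simeq\;\Map_\M(C\times\theta,D)\;\simeq\;\Map(LC\times\widehat\theta,LD).$$
The last term is the mapping space from $LC$ to $LD$ in $(\bwCat)_\theta$. There is an adjunction of the same form for $(\bwCat)_\theta$, and the functors $L$, $\mathbf L_\theta$ commute with $i$, with $u$ and with the counits. So the displayed equivalence is the map induced by $\mathbf L_\theta$. Also, $\mathbf L_\theta$ is essentially surjective by Corollary \ref{cor:rect}. Hence $\mathbf L_\theta$ is the localization at $\W_\theta$.

A map $(\bnCat)_\bullet\to Y_\bullet$ inverts every $\W_\theta$ as soon as it inverts $\W$. By \eqref{eq:levels}, it follows that $\Map(\bwCat,Y)$ is the subspace of $\Map(\bnCat,Y)$ on the functors that invert $\W$. The statement for $\Fun$ is obtained by applying this to $\Fun(Z,Y)$ in place of $Y$, for every $Z$, and using {\bf S1}.
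\end{proof}

We now return to bicategories. By \cite{Ca}, the homotopy theory of bicategories is equivalent to that of the $(\infty,2)$-categories whose homs are ordinary categories, a strict 2-category $C$ corresponding to $\widehat C$. The inclusion of these in $\Cat_{(\infty,2)}$ has a left adjoint $h_2$, which replaces each hom by its homotopy category. Since $h_2$ preserves finite products, the internal hom between two bicategories is the bicategory $\Hom$ of pseudofunctors, pseudonatural transformations and modifications, and $\Fun(X,\mathcal D)\simeq\Hom(h_2X,\mathcal D)$ for every bicategory $\mathcal D$. The case $n=1$ of Theorem \ref{th:higher} then gives:

\begin{corollary}\label{cor:bicat}
The homotopy 2-category $h_2\bCat_{(\infty,1)}$ of $\infty$-categories is the bicategorical localization of the 2-category $\bCat$ with respect to $\W$. That is, for every bicategory $\mathcal D$, precomposition with $\bCat\to h_2\bCat_{(\infty,1)}$ is a biequivalence from $\Hom(h_2\bCat_{(\infty,1)},\mathcal D)$ to the full subbicategory of $\Hom(\bCat,\mathcal D)$ on the pseudofunctors that invert $\W$. \qed
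\end{corollary}

\begin{remark}
For the same reason, if $C$ is a 2-category then $h_2LC$ is the bicategorical localization of $C$ at its split arrows. The construction by homotopies of \cite{DDS} applies to this class: the 3 for 2 hypothesis serves there only to ensure that a section and its retraction belong to the class together. So that construction computes $h_2LC$. By Corollary \ref{cor:rect}, every small bicategory arises in this way up to biequivalence.
\end{remark}

\appendix

\section{On idempotents and presheaf topoi}

The functor $L$ is not invariant under Cauchy completion, because it does not invert the idempotents that do not split. In this appendix we consider a variant which is. Let $L'C$ be the localization of $\widehat C$ at all the idempotent arrows of $C$, and let $\W'$ be the class of $n$-functors inverted by $L'$. If $ts=\id$ then $st$ is idempotent, so $L'$ also inverts the split arrows. It is known that inverting idempotents can create higher homotopy: \cite{Fi} exhibits a monoid with five elements, all idempotent, whose classifying space is the 2-sphere.

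\begin{proposition}\label{prop:idem}
Theorems \ref{th:model}, \ref{th:main} and \ref{th:higher} hold with $L'$ and $\W'$ in place of $L$ and $\W$.
\end{proposition}

\begin{proof}
Let $\Idem$ be the monoid $\{1,e\}$ with $e^2=e$. It is finitely presentable. Its classifying space is contractible, since $e$ is a natural transformation from the identity functor to the constant one. The objects of $\Theta_n$ have no idempotent arrows other than the identities. So the proofs of Proposition \ref{prop:basic} and Theorem \ref{th:main} apply with $\Idem$ in place of $\Ret$. The only other point that needs a new argument is Lemma \ref{lem:split}.

Let then $F$ invert $T$ and the idempotents of $E_0$ and $E_1$, and let $u:x\to x$ be an idempotent of $K_0$, of length $k$. The length of $u^2$ is at least $2k-1$, so $k\le1$. If $k=0$ and $x$ is in $E_0$ or $E_1$, there is nothing to prove. In the remaining cases we claim that $x\in A$ and that $t_{i,x}\,u=u'\,t_{i,x}$ for some $i$ and some arrow $u'$ of $E_i$.

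If $k=0$ we take $i=0$ and $u'=f_0(u)$. If $k=1$, write $u=g_1s_tg_0$ with $t=t_{i,a}$. By \eqref{eq:reduced} the object $x$ is not in $E_i$, and $g_0:x\to f_ia$ is an arrow of $G$. So $x\in A$ and $g_0=v'\,t_{i,x}$ with $v'$ in $E_i$, and we take $u'=f_i(g_1)v'$.

Since $t_{i,x}$ is a retraction in $K$, the arrow $u'$ is idempotent. Hence $Fu'$ is invertible, and so is $Fu$.
\end{proof}

Consider the 2-category whose objects are the presheaf topoi, whose arrows are the essential geometric morphisms $f$, and whose 2-cells are the natural transformations between the functors $f_!$. It is biequivalent to the full sub-2-category of $\bCat$ on the Cauchy complete categories.

\begin{corollary}
The $(\infty,2)$-category of $\infty$-categories is a localization of the 2-category of presheaf topoi and essential geometric morphisms.
\end{corollary}

\begin{proof}
We show that the inclusion of a category $C$ in its Cauchy completion $\overline C$ is in $\W'$. Let $Y$ be an $\infty$-category, with idempotent completion $Y'$. Restriction $\Fun(\overline C,Y')\to\Fun(C,Y')$ is an equivalence \cite[\S5.1.4]{HTT}. If $F:C\to Y$ inverts the idempotents, its extension to $\overline C$ inverts the section and the retraction that split each idempotent of $C$. So the extension takes its values in $Y$. It also inverts the idempotents of $\overline C$, since each of them is the composite of such a section, an idempotent of $C$ and such a retraction. Thus $L'C\simeq L'\overline C$.

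Cauchy completion is a 2-functor, and $C\to\overline C$ is a 2-natural transformation with components in $\W'$. It follows that $\bCat$ and its full sub-2-category of Cauchy complete categories have the same localization at $\W'$. We conclude by Proposition \ref{prop:idem}.
\end{proof}

\end{document}
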